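\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\Ad}{\mathbb A}
\newcommand{\p}{\mathfrak p}\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}\newcommand{\ff}{\mathbf f}\newcommand{\UU}{\mathbf U}
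\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\ver}{ver}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\adj}{adj}

\title{Non-abelian congruences between special values of\\ $L$-functions of $\ZZ$-constructible sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The special value formula for a $\ZZ$-constructible sheaf $\cF$ on an arithmetic curve provides a basis of the determinant of its Weil-\'etale cohomology. Over number fields containing an imaginary quadratic field $k$, we show that this basis modulo $p^n$ depends only on $\cF/p^n$. Here $p$ is odd, unramified and split in $k$. The congruence is exact for virtual permutation characters, and holds up to a $(p-1)$-th root of unity in general. The Sylow $p$-subgroups of the monodromy group are arbitrary, and so is the ramification away from $p$. We deduce the $p$-part of the equivariant Tamagawa number conjecture for the corresponding $S_n$-extensions, for every $n$. The key input is a non-abelian congruence between $p$-adic Hecke $L$-functions, proved by equivariant localization.
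\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Lic}, Lichtenbaum proposed to read the leading term of a zeta function at $s=0$ from Weil-\'etale cohomology. After work of Tran \cite{Tran} and Geisser--Suzuki \cite{GS}, A.~Morin proved such a formula for every $\ZZ$-constructible sheaf $\cF$ on a regular arithmetic curve $U$ \cite[Theorem C]{Mor}. At a prime $p$, it says that $L_U^*(\cF,0)$ and the regulator define a basis $z(\cF)$ of the line
\[
\Delta(\cF)={\det}_{\ZZ_p}^{-1}R\Gamma_c(U,\cF\otimes\ZZ_p).
\]
This locates $z(\cF)$ only up to a $p$-adic unit. The conjectures of Kato \cite{Kato} and Burns--Flach \cite{BF} predict more. If $\cF$ has torsion-free stalks, then $\Delta(\cF)/p^n$ depends only on $\cF/p^n$, and the same should be true of $z(\cF)$ modulo $p^n$. In positive characteristic the equivariant formula is known \cite{Mor2}.

In this paper we prove such congruences over number fields. Fix an imaginary quadratic field $k$ and an odd prime $p$ that splits in $k$. A number field is \emph{admissible} if it contains $k$ and is unramified at $p$. Let $K$ be admissible and $U$ an open subscheme of $\Spec\cO_K$. A \emph{virtual permutation character} is an integral combination of characters $\Ind_H^G1$.

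\begin{introthm}[Congruences between special values]\label{A}
Let $\cF,\cF'$ be $\ZZ$-constructible sheaves on $U$ with torsion-free stalks, whose generic fibres become constant over an admissible field. Any isomorphism $\cF/p^n\simeq\cF'/p^n$ carries $z(\cF)$ to $\zeta z(\cF')$ modulo $p^n$, where $\zeta^{p-1}=1$. If the characters of $\cF$ and $\cF'$ differ by a virtual permutation character, then $\zeta=1$.
\end{introthm}

\begin{introthm}\label{B}
Let $L/K$ be a Galois extension of admissible fields with group $G$. If every character of $G$ is a virtual permutation character, for instance if $G=S_n$, then the $p$-part of the equivariant Tamagawa number conjecture holds for $(h^0(\Spec L),\ZZ[G])$.
\end{introthm}

The Sylow $p$-subgroups of $G$ may be non-abelian, and any power of $p$ may divide the ramification indices of $L/K$. For $p>n$ the order $\ZZ_p[S_n]$ is maximal, and the conjecture follows from \cite[II.6.8]{Tate}. Hence:

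\begin{introcor}
Let $L/K$ be any $S_n$-extension of number fields such that the odd primes $p\le n$ are unramified in $L$. If these primes split in an imaginary quadratic field $k\not\subset L$, then the conjecture holds for $Lk/Kk$ away from $2$.
\end{introcor}

The closest earlier result is that of Johnston--Nickel \cite{JN}. They treat totally real extensions with the same Galois groups, assuming Leopoldt's conjecture and the vanishing of a $\mu$-invariant; for abelian Sylow subgroups the latter assumption is removed in \cite{JN2}. For abelian extensions of $k$ the conjecture at $p$ is due to Bley \cite{Bley} and Bullach--Hofer \cite{BH}, and we use their result.

The passage from abelian to non-abelian groups rests on the torsion congruences of Kato, Ritter--Weiss \cite{RW} and Kakde \cite{Kak}. For totally real fields, and for CM fields in the work of Bouganis \cite{Bou}, these come from the $q$-expansion principle. That tool is not available for a general admissible field $F$. We replace it by localization on a compact manifold. Let $\theta_F$ be the $p$-adic Hecke $L$-function of $F$ at characters of finite order, as defined in \eqref{theta}. It has coefficients in $R=W(\overline{\mathbb F}_p)$, whose Frobenius we denote by $\varphi$.

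\begin{introthm}[Torsion congruence]\label{D}
Let $L/F''$ be a Galois extension of admissible fields, and $H=\Gal(L/F)$ an abelian normal subgroup whose quotient $C$ is a non-trivial cyclic $p$-group. Let $F'$ be the intermediate field with $[F:F']=p$. Let $S$ be a finite non-empty set of primes of $F''$, prime to $p$ and containing those ramified in $L$. There are $c\in R$ and $h\in H^C$ such that
\[
\theta_{F,S}\equiv c\,h\,\varphi(\ver\theta_{F',S})\pmod{\Tr_CR[H]},
\]
where $\ver:\Gal(L/F')^{ab}\to H$ is the transfer.
\end{introthm}

These $p$-adic $L$-functions are due to Colmez--Schneps \cite{CS}, Bergeron--Charollois--Garc\'ia \cite{BCG} and Kings--Sprang \cite{KS}. In section \ref{eis} we construct them from a variant of the equivariant coherent class of \cite{KS}. We also prove a class number formula for them, analogous to Colmez's residue formula \cite{Col}, using the local cocycles of Dasgupta--Spie\ss\ \cite{DS}. Theorem \ref{D} is proved in section \ref{tors}. In section \ref{comp} we compare $\theta_F$ with the Weil-\'etale complex. The auxiliary primes used there are patched along an ultrafilter, as in \cite{Swe}, and denominators are removed by enlarging the extension, an idea found in \cite{BBDS}. Section \ref{final} concludes.

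We do not obtain the full conjecture. The prime $2$, ramified or non-split primes, base fields not containing $k$, and the value of $\zeta$ for other rational characters are not treated.

\paragraph*{Conventions}
We identify $\CC$ with $\CC_p$. This singles out a prime $\p$ of $k$, with $p=\p\bar\p$. For $F$ admissible put $d=[F:k]$. An archimedean place $w$ corresponds to a $k$-embedding $\sigma_w$, and we put $\ell_w=p^{-1}\log_p\circ\,\sigma_w$. The $\ell_w$ form an $R$-basis of $\Hom(\cO_{F,\p}^\times,R)$. We write $R_n=R/p^n$. Reciprocity maps send uniformizers to arithmetic Frobenius elements. For a matrix $y$ over a group ring, $\Det y$ is the function $\rho\mapsto\det\rho(y)$. The letter $\chi$ denotes a linear character, and $F(\chi)$ the field that it cuts out.

\section{The zeta element}\label{zeta}

\subsection{Construction}

Let $L/F$ be a Galois extension of admissible fields with group $G$. For a finite set $S$ of primes of $F$, let $Y_S$ be the free $\ZZ_p$-module on the places of $L$ that are archimedean or above $S$, and $X_S\subset Y_S$ its part of degree zero. The regulator $\lambda(x)=-\sum\log|x|_w\,w$ is an isomorphism $\cO_{L,S}^\times\otimes\CC\simeq X_S\otimes\CC$.

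Suppose that $S$ contains the ramified primes. The complex $W_S=R\Hom(R\Gamma_{W,c}(\cO_{L,S},\ZZ),\ZZ_p)[-2]$ is perfect over $\ZZ_p[G]$. Its cohomology consists of $H^0=\cO_{L,S}^\times\otimes\ZZ_p$ and an extension $H^1$ of $X_S$ by the $p$-part of the $S$-class group \cite[\S2]{BKS}. As $\mu_p\not\subset L$, it is represented by a map $f:P\to P$ with $P$ free. After choosing splittings, $f$ and $\lambda$ combine into an automorphism $\tilde f$ of $P\otimes\CC$. Put
\[
u(\rho)=L_S^*(\rho^\vee,0)\big/\det\bigl(\tilde f\mid\Hom_G(\rho,P\otimes\CC)\bigr).
\]
Modulo $\Det\ZZ_p[G]^\times$, this function is independent of $S$ and of all choices, and is compatible with induction and inflation. The $p$-part of the equivariant Tamagawa number conjecture states that $u\in\Det\ZZ_p[G]^\times$ \cite{Bur}. Units lift along surjections of group rings, so we can fix one function $u$ on all Artin characters of $k$ unramified at $p$. We evaluate it on characters of larger fields by induction, and we always choose bases so that $f$ gives this $u$.

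Let $\cF$ be as in Theorem \ref{A}. Choose $\Spec\cO_{K,S}\subset U$ on which $p$ is invertible and $\cF$ is given by a $G$-lattice $T$. The cohomology of a closed point is the fibre of $1-\mathrm{Frob}$, so its determinant is canonically trivial. Hence $\Delta(\cF)=\det\Hom_G(T,W_S)$. The complex $P\to P$ gives this line a basis $b_T$, and the zeta element is
\begin{equation}\label{z}
z(\cF)=u(T)\,b_T .
\end{equation}
The special value formula says that $u(T)\in\ZZ_p^\times$.

\subsection{The $p$-adic regulators}

From now on, sets of primes contain no prime above $\p$. Let $Q$ be a finite set of primes split in $L$ and disjoint from $S$. Given homomorphisms $\psi_q:F_q^\times\to\ZZ_p$ for $q\in Q$, define on $(S\cup Q)$-units
\[
\lambda_\psi(x)=\sum_{w\mid\infty}\ell_w(x)\,w+\sum_{q\in Q}\sum_{w\mid q}\psi_q(x_w)\,w\ \in\ Y_Q\otimes R .
\]
Call $\rho$ \emph{$S$-regular} if $X_{S\cup Q}\to Y_Q$ is an isomorphism on $\rho$-parts. For $\chi\neq1$ this means that $\chi$ is non-trivial on each decomposition group above $S$. For $\chi=1$ it means $|S|=1$. For any $S$ and any $S$-regular $\rho$, put
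\[
D_{S,Q}(\rho;\psi)=L^*_{S\cup Q}(\rho^\vee,0)\det\bigl(\lambda_\psi\lambda^{-1}\mid\Hom_G(\rho,Y_Q\otimes\CC)\bigr).
\]
This satisfies the Artin formalism. Enlarging $S$ multiplies it by Euler factors, and a prime $q$ with $\psi_q=\ord_q$ can be removed from $Q$.

Now let $S$ be non-empty and contain the ramified primes. The target of $f$ surjects onto the free module $Y_\emptyset$, so it splits as $Y_\emptyset\oplus P'$ with $f(P)\subset P'$. Since $P/H^0$ is torsion-free, equivariant maps from $H^0$ to free modules extend to $P$. Extend $\ell=\sum\ell_w\,w$ and put $\ff_S=\Det(\ell\oplus f)$. Then $\ff_S(\rho)=D_{S,\emptyset}(\rho)/u(\rho)$ if $\rho$ is $S$-regular, and $\ff_S(\rho)=0$ otherwise. In the same way $D_{S,Q}/u$ is the determinant of an integral matrix. In particular it makes sense modulo $p^N$ when the $\psi_q$ take values in $\ZZ/p^N$.

Let $\psi:G_F\to\ZZ/p^N$ be unramified outside $S\cup Q$, with local components $\psi_q$. We twist by the character $(1+t)^\psi$. Congruences involving $t$ are taken modulo $(p^n,t^{|Q|+1})$, with $N$ large compared with $n$ and $|Q|$.

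\begin{lem}\label{bock}
If $\chi$ is $S$-regular, then $\ff_{S\cup Q}(\chi(1+t)^\psi)\equiv u(\chi)^{-1}D_{S,Q}(\chi;\psi)\,t^{|Q|}$.
\end{lem}

\begin{proof}
Work over the field cut out by $\chi$ and $\psi$. Choose a presentation in which one basis vector of the target is attached to each $q\in Q$. The corresponding row of $f$ is divisible by $t$. Its quotient by $t$, at $t=0$, restricts on units to a Bockstein homomorphism, and this is the reciprocity map $\psi_q$ \cite[\S5]{BKS}. Take determinants.
\end{proof}

\section{The Eisenstein class}\label{eis}

\subsection{Construction}

Let $\cE/R$ be an elliptic curve with multiplication by $\cO_k$, and choose a generator of its invariant differentials. We may assume that the period lattice is $\Omega\cO_k$. For a fractional ideal $\fa$ of $F$ prime to $\p$, put $A_\fa=\fa\otimes_{\cO_k}\cE$. Thus $A_\fa(\CC)=\CC^d/\Omega\fa$, with coordinates $z_i$ indexed by the embeddings. Put $dz=dz_1\wedge\dots\wedge dz_d$ and $\partial=\prod\partial/\partial z_i$; both are defined over $R$.

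The isogenies $A_\fb\to A_\fa$ for $\fb\subset\fa$ are \'etale. The group $\Gamma$ of elements of $F^\times$ prime to $\p$ acts on this tower. The common formal group $\hat A$ is a formal torus, whose character lattice $M$ we identify with $\cO_{F,\p}$ by the trace. Functions on $\hat A$ are measures on $M$, and $\partial$ acts as multiplication by $\nu(x)=\Omega_p^dN_{F/k}(x)$ for some $\Omega_p\in R^\times$.

Let $\Ad$ be the ring of finite adeles of $F$ away from $\p$. Put $\cS=C_c^\infty(\Ad,\ZZ)$, and let $\cS_0$ be the kernel of evaluation at $0$. An element $\phi\in\cS$ is a finite sum of torsion sections of some $A_\fa$. It has a cycle class $\delta_\phi$ in the $d$-th local cohomology of $\Omega^d$.

Let $\cC$ be the colimit over $\fa$ of the Cousin complexes of $\Omega^d$ on $A_\fa\otimes R_n$. Localization at the origin gives an exact sequence
\[
0\to\cC'\to\cC\to\cC_0\to0,
\]
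where $\cC_0$ resolves the stalk $\Omega^d_0$. The infinitesimal groups $\hat A[p^N]$ act by translation, so locally constant functions on $M$ act on these complexes. Translations act trivially on $H^*(A_\fa,\Omega^d)$. Therefore $\cT\cC$ is exact, where $\cT=C_c^\infty(M\smallsetminus0,R_n)$, and $\cT\cC'\simeq\cT\Omega^d_0[-1]$. The map $\phi\otimes g\mapsto g\delta_\phi$ sends $\cS_0\otimes\cT$ to the top term of $\cT\cC'$. Evaluating at the origin, we obtain the \emph{Eisenstein class}
\[
\mathrm{Eis}_F\in\Ext_\Gamma^{d-1}(\cS_0\otimes\cT,R_n\,dz).
\]
It is also equivariant for automorphisms of $F/k$.

Let $g_0=\nu^{-1}1_{M^\times}$. Modulo $p^n$ it acts as $\partial^{j-1}$, for $j=m!$ with $m$ large. The functional $e(\eta)=(g_0\eta/dz)(0)$ is invariant under $\cO_{F,\p}^\times$, and does not depend on the chosen differential. Taking $g=g_0$ thus gives a class $\varrho\in\Ext_\Gamma^{d-1}(\cS_0,R_n)$.

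\begin{lem}\label{res}
The boundary $\omega\in H^d(\Gamma,R_n)$ of $\varrho$ for the sequence $0\to\cS_0\to\cS\to\ZZ\to0$ is, as an alternating form on $\Gamma$,
\[
\omega=\pm\prod_{v\mid\p}c(f_v)\cdot\ell_1\wedge\dots\wedge\ell_d .
\]
The sign depends only on $d$, and $c(f_v)\in R$ depends only on the residue degree $f_v$.
\end{lem}

\begin{proof}
The sequence maps to $0\to\cC'\to\cC\to\cC_0\to0$. So $\pm\omega$ is the image under $e$ of the equivariant cycle class of the origin. This class can be computed on $\hat A$, hence comes from $H^d(\cO_{F,\p}^\times,R_n)$. It is the external product of the corresponding classes for the factors of $\hat A$ indexed by $v\mid\p$. An alternating $f_v$-form on $\cO_{F_v}^\times$ with values in $R_n$ is a multiple of the wedge product of the $\ell_w$ belonging to $v$. The multiples are compatible as $n$ varies. The signs arising from the product can be absorbed into the $c(f_v)$ and a sign depending on $d$.
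\end{proof}

\subsection{Interpolation}

Let $\mathfrak h=\RR_{>0}^d/\RR_{>0}$, with $a\in F^\times$ acting through $(|\sigma_ia|^{-2})_i$. Let $\cU$ be a subgroup of finite index of the units congruent to $1$ modulo $\p$. It is torsion-free and has norm $1$ to $k$. The orientation of $\mathfrak h$ gives a generator $[\cU]$ of $H_{d-1}(\cU,\ZZ)$.

\begin{prop}\label{interp}
Let $\phi\in\cS_0$ be fixed by $\cU$. For $j=m!$ large, and with a sign depending only on $d$,
\[
\langle\varrho(\phi),[\cU]\rangle\equiv\pm\Bigl(\frac{(j-1)!}{\Omega^j}\Bigr)^d\sum_{x\in\cO_{F,(\p)}/\cU}\frac{\phi(x)}{N_{F/k}(x)^j}\pmod{p^n},
\]
and the right-hand side lies in $R$.
\end{prop}

\begin{proof}
Let $Z\subset A=A_\fa$ be the support of $\phi$. Since $\partial$ kills $H^*(A,\Omega^d)$ and $\cU$ has cohomological dimension $d-1$, the operator $\partial^d$ kills $H^*_\cU(A,\Omega^d)$. So for $i\ge d$ there is a class $\xi\in H^{d-1}_\cU(A\smallsetminus Z,\Omega^d)$ with residue $\partial^i\delta_\phi$, and for $j>i+d$ the class $\partial^{j-1-i}\xi$ does not depend on $\xi$. This holds over $R$, over $R_n$, and on the complex torus. Modulo $p^n$, the value of this class at the origin is $\pm\varrho(\phi)$.

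We compute it over $\CC$. For $h\in\mathfrak h$ put $y_i=h_i\bar z_i$, and consider the Bochner--Martinelli form
\[
B=(d-1)!\,\frac{\sum_i(-1)^{i-1}y_i\,dy_1\cdots\widehat{dy_i}\cdots dy_d}{(\sum y_iz_i)^d}\wedge dz .
\]
It is $\cU$-invariant, is closed for $\bar\partial+d_h$, and has residue $\pm\delta_0$. For $i\geq 2$ the series $\sum_x\phi(x)(\partial^iB)(z-\Omega x,h)$ converges with all its derivatives, so it represents a choice of $\pm\xi$. The substitution $t_i=h_i|z_i|^2/\sum_l h_l|z_l|^2$ gives $\int_{\mathfrak h}B=\pm dz/(z_1\cdots z_d)$. Unfold the integral over $\mathfrak h/\cU$, differentiate, and set $z=0$.
\end{proof}

For an ideal $\fb$ of $F$, write $(N_{F/k}\fb)^{h_k}=(\alpha)$ and put $\nu_j(\fb)=\alpha^{j/h_k}$. Let $L/F$ be abelian with group $H$ and unramified above $\p$. Let $S\ne\emptyset$ contain the ramified primes. Define
\begin{equation}\label{theta}
\theta_S=\theta_{F,S}=\lim_{j=m!}\Bigl(\frac{(j-1)!}{\Omega^j}\Bigr)^d\sum_{(\fb,S)=1}\nu_j(\fb)^{-1}\sigma_\fb^{-1}\ \in R[H],
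\end{equation}
where $\fb$ runs over integral ideals and $\sigma_\fb$ is the Artin symbol. The $p$-adic limit exists by Proposition \ref{interp}, because $\nu_j(\fa)\to1$ for $\fa$ prime to $\p$. For each $j$ the sum is an Euler product. So $\theta$ satisfies the Artin formalism, and $\theta_{S\cup v}=(1-\sigma_v^{-1})\theta_S$.

For $F=k$, the complex and $p$-adic Kronecker limit formulas \cite[II.5.1, II.5.2]{dS} express $L_S'(\chi^{-1},0)$ and $\theta_S(\chi)$ through the same elliptic units. They give
\begin{equation}\label{kron}
\theta_{k,S}(\chi)=\gamma(\chi)u(\chi)\ff_S(\chi),\qquad \gamma(\rho):=b^{\dim\rho}\det(p-\sigma_\p\mid\rho),
\end{equation}
with a fixed sign $b$. We put $\gamma_F=\gamma(\Ind_F^k1)=b^d\prod_{v\mid\p}(Nv-1)$.

\subsection{The class number formula}

\begin{prop}\label{cnf}
Let $L/F$ and $S$ be as in \eqref{theta}, let $Q$ split in $L$, and let $\psi:G_F\to\ZZ/p^N$ be unramified outside $S\cup Q$.
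\begin{enumerate}[label=\alph*.]
\item The twist of $\theta_{S\cup Q}$ by $(1+t)^\psi$ is congruent to $\kappa_{S,Q}\,t^{|Q|}$, where $\kappa_{S,Q}\in R_n[H]$ is a multilinear function of $(\psi_q)_{q\in Q}$.
\item If $H=1$ and $S=\{v_0\}$, then $\kappa_{S,Q}=\gamma_FD_{S,Q}(1;\psi)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Psi$ be the idele class character given by the Artin map to $H$ times $(1+t)^\psi$. Let $a\in F_v^\times$ act on functions by $(a\phi)(x)=\Psi_v(a)\phi(x/a)$. Then $c_v(a)=(1-a)(\Psi_v1_{\cO_v})$ is a cocycle with values in $C_c^\infty(F_v^\times)$.

Let $\Gamma'$ be the group of $(S\cup Q)$-units congruent to $1$ modulo $\p$, and $\cU=\Gamma'\cap\cO_F^\times$. The index $i$ of $\Gamma'$ in the group of all $(S\cup Q)$-units is prime to $p$. On $\Gamma'$ the twists $\Psi_v$, $v\in S\cup Q$, cancel. By Shapiro's lemma, the cap product of $\bigcup_{v\in S\cup Q}c_v$ with $[\Gamma']$ is $[\cU]\otimes\Psi1_{\mathcal D}$. Here $\mathcal D\subset\prod F_v^\times$ is a union of cosets of $\prod\cO_v^\times$ that is a fundamental domain for $\Gamma'/\cU$. Proposition \ref{interp} therefore gives
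\begin{equation}\label{cup}
\theta_{S\cup Q}(\Psi)=\pm\frac1i\sum_\fa\Psi(\fa)\Bigl\langle\varrho\cup\Bigl(1_\fa\otimes\bigcup c_v\Bigr),[\Gamma']\Bigr\rangle ,
\end{equation}
where $\fa$ runs over representatives of the $(S\cup Q)$-class group and $1_\fa$ is the component outside $S\cup Q$.

For $q\in Q$, the cocycle $c_q$ is cohomologous in $C_c^\infty(F_q)$ to $c_q'(a)=(1-a)((\Psi_q-1)1_{\cO_q})$. This is divisible by $t$, is linear in $\psi_q$ modulo $t^2$, and has value $\Psi_q(a)-1$ at $0$. As $S\neq\emptyset$, replacing $c_q$ by $c'_q$ keeps the product in $\cS_0$. This proves a.

In case b, the cocycle $c_{v_0}$ modulo $t$ is the boundary of $\pm1$ under evaluation at $0$. So the coefficient of $t^{|Q|}$ in each term of \eqref{cup} is $\pm\langle\omega\cup\bigcup\psi_q,[\Gamma']\rangle$. Up to a sign depending on $d$ and $|Q|$, the class $[\Gamma']$ is oriented by the regulator. Lemma \ref{res} and the analytic class number formula give
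\[
\kappa_{S,Q}=s(d,|Q|)\prod_{v\mid\p}c(f_v)\cdot D_{S,Q}(1;\psi),
\]
with a universal sign $s(d,|Q|)$.

We find the constants by testing. Take $F/k$ cyclic of degree $d$, with $\bar\p$ inert and with $\p$ either totally split or inert (Grunwald--Wang). Take $v_0=\bar\p$. For $Q=\emptyset$, statement b follows from \eqref{kron} and the Artin formalism, and both sides are non-zero by Brumer's theorem \cite{Bru}. For general $|Q|$, take $\psi$ from the $\ZZ_p$-extension of $k$ unramified outside $\bar\p$, and primes $q$ with $\psi(\sigma_q)\ne0$. Both sides are then multiplied by $\prod\psi(\sigma_q)$. Hence $s(d,|Q|)=s(d)$, and
\[
s(d)c(1)^d=b^d(p-1)^d,\qquad s(d)c(d)=b^d(p^d-1).
\]
The first equation gives $s(d)=s(1)^d$. The second then gives $s(d)\prod c(f_v)=\gamma_F$ for every $F$.
\end{proof}

\section{The torsion congruence}\label{tors}

\begin{proof}[Proof of Theorem \ref{D}]
Let $Z\subset C$ be the subgroup of order $p$. A prime on a symbol refers to $F'=F^Z$. Fix $n$ with $p^n\ge|C|$, and take $N$ large.

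\emph{The manifold.} Let $\cK=\cK_S\times\prod_{v\notin S}\cO_v^\times\subset\Ad^\times$, where $\cK_S$ is a small $C$-stable open group of principal units. Let $\Gamma_N=\{a\in\Gamma:a\equiv1\bmod\p^N\}$, and put
\[
\cM=\Gamma_N\backslash(\mathfrak h\times\Ad^\times/\cK).
\]
This is a closed oriented $C$-manifold of dimension $d-1$. Its components form a ray class group, which maps onto $H$. We can also view $\cM$ as the quotient by $F^\times$ of the product of $\mathfrak h$ with the finite ideles modulo $\cK\times(1+p^NM)$. This last group has trivial $H^1(Z,-)$, and so does $F^\times$. Hence $\cM^Z=\cM'$, and the induced map on components is the transfer. The normal bundle of $\cM'$ is constant, and its fibre is a representation of $C$ that is free away from $0$. Its Euler class $\epsilon_0$ therefore comes from $C$ and is invertible in Tate cohomology.

For $x\in\Ad^\times/\cK$, let $\phi_x$ be the characteristic function of $x(\cK_S\times\prod_{v\notin S}\cO_v)$. Pull back $\mathrm{Eis}_F$ along
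\begin{equation}\label{test1}
x\mapsto\phi_x\otimes1_{1+p^NM}.
\end{equation}
This gives a class $\alpha\in H_C^{d-1}(\cM,R_n)$. Integrate $\alpha$ over each component and map the result to $R_n[H]$ by the inverse of the Artin map. We obtain $\theta_{F,S}$ up to a constant unit. Indeed, this is Proposition \ref{interp}, after writing $M^\times$ as a union of cosets of $1+p^NM$ and moving each of them to $1+p^NM$ by an element of $\Gamma$. The same holds for the class $\alpha'$ on $\cM'$.

By the localization theorem \cite{AP}, in $\hat H^0(C,R_n[\pi_0\cM])$ we have
\begin{equation}\label{loc}
\int_\cM\alpha=\int_{\cM'}\epsilon_0^{-1}\,\alpha|_{\cM'} .
\end{equation}

\emph{Changing the test function.} Write $F=F'\oplus F_0$, with $F_0$ the kernel of the trace. Put $M_0=M\cap F_{0,\p}$, and let $\Lambda_0$ be the lattice of integral elements of $\Ad$ of trace zero. For $x\in\Ad'^\times$ consider
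\begin{equation}\label{test2}
x\mapsto(\phi'_x\otimes1_{x\Lambda_0})\otimes(1_{1+p^NM'}\otimes1_{M_0}).
\end{equation}
The maps \eqref{test1} and \eqref{test2} are $\Gamma_N'\rtimes C$-equivariant, and their values agree on $\Ad'\times M'=(\Ad\times M)^Z$. The stabilizer of a point of $\cM'$ is a cyclic $p$-group containing $Z$, so it acts freely on the complement of $\Ad'\times M'$. The functions supported on this complement form an induced module for it. The difference of the two resulting classes thus comes from a local system on $\cM'$ with cohomologically trivial stalks, and it vanishes in $\hat H_C^*(\cM',R_n)$. So we may compute $\alpha|_{\cM'}$ with \eqref{test2}.

\emph{The product formula.} The trace to $F'$ and the projection to $F_0$ give an isogeny of towers $A\to A'\times A_0$ with infinitesimal kernel. It is dual to the inclusion $M'\oplus M_0\subset M$. Its trace map identifies the part of $\Omega^d_A$ supported on $M'\oplus M_0$ with $\Omega^d_{A'\times A_0}$, and preserves cycle classes of points. Hence \eqref{test2} can be evaluated on $A'\times A_0$, where it is an external product. The trace is multiplication by $p$ on $\Ad'$, so $\phi'_x$ becomes $\phi'_{px}$.

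A trivialization of the cycle class on $A'$, multiplied by the cycle class on $A_0$, trivializes the cycle class on the product. Since $\cT\cC$ is exact, this trivialization computes $\mathrm{Eis}_F$. Thus, up to a constant unit,
\[
\alpha|_{\cM'}=[p]^*\alpha'\cup\epsilon\qquad\text{in }\hat H^*_C(\cM',R_n).
\]
Here $[p]$ is translation by $p\in\Ad'^\times$, and $\epsilon\in H^{d-d'}(\Gamma_N'\rtimes C,R_n)$ is the restriction to the origin of the cycle class of the origin of $\hat A_0$.

The ring of functions on $\hat A_0$ is $R_n[[M_0]]$, and that cycle class is a generator of the continuous cohomology $H^{d-d'}(M_0,R_n[[M_0]])$. So $\epsilon$ is the restriction of a continuous class of the profinite group $(1+p^nM')\rtimes C$. For $N$ large it is inflated from $C$, and then $\epsilon=c\,\epsilon_0$ for a constant $c\in R_n$. Now \eqref{loc} gives
\[
\theta_{F,S}\equiv c\,h\ver\theta_{F',S}\pmod{\Tr_CR[H]},
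\]
after changing $c$ by a unit. Here $h$ is the Artin symbol of an idele of $k$, and we have used $p^nR[H]^C\subset\Tr_CR[H]$.

Finally, by the main theorem of complex multiplication, $\varphi$ carries the tower $(A'_\fa)$ to an isomorphic tower, and acts on its torsion sections through an idele of $k$. The functional $e$ is intrinsic. So $\varphi(\theta_{F',S})$ is $\theta_{F',S}$ times the Artin symbol of such an idele, which we absorb into $h$.
\end{proof}

The algebraic counterpart is a case of the M\"obius--Wall congruence of \cite{RW}.

\begin{lem}\label{wall}
Let $H\subset H'\subset H''$ be finite groups, with $H$ normal in $H''$, with $C=H''/H$ a cyclic $p$-group, and with $[H':H]=p$. Let $y$ be a square matrix over $R[H'']$, with determinants $y_H\in R[H^{ab}]$ and $y_{H'}\in R[H'^{ab}]$. Then $y_H\equiv\varphi(\ver y_{H'})$ modulo $\Tr_CR[H^{ab}]$.
\end{lem}

\begin{proof}
Modulo a high power of $p$, the entries are sums of elements of $\mu\times H''$, where $\mu$ is a finite group of roots of unity of order prime to $p$. On $\mu$ the transfer equals $\varphi$, so we may absorb $\mu$ into $H$. Then $y$ is the adjacency matrix of a directed graph with a free action of $H''$. The determinant $y_H$ is a signed sum over the $H$-invariant sets of edges that define a permutation of the vertices. The group $C$ permutes these sets, and its free orbits contribute traces. The remaining sets are the $H'$-invariant ones. Each contributes the transfer of its term in $y_{H'}$, with the same sign because $p$ is odd.
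\end{proof}

\section{Comparison with the Weil-\'etale complex}\label{comp}

\subsection{Auxiliary primes}

\begin{lem}\label{cheb}
Let $F$ be a number field unramified at $p$. Let $\tilde F/F$ be a finite Galois extension unramified at some place above $p$, and let $\sigma\in\Gal(\tilde F/F)$.
\begin{enumerate}[label=\alph*.]
\item Let $V\subset F^\times/p^N$ be a finite subgroup and $\alpha\in\Hom(V,\ZZ/p^N)$. There are infinitely many primes $q$ of degree one, with Frobenius $\sigma$ and $Nq\equiv1\bmod p^N$, admitting a homomorphism $\log_q:F_q^\times\to\ZZ/p^N$ that is surjective on units and restricts to $\alpha$.
\item Let $\psi_v:F_v^\times\to\ZZ/p^N$ be given for $v$ in a finite set $T$. There are such a prime $v_0$ and a character $\psi:G_F\to\ZZ/p^N$ with these local components, unramified outside $T\cup\{v_0\}$ and surjective on inertia at $v_0$.
\end{enumerate}
\end{lem}

\begin{proof}
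The field $F(\mu_{p^N},V^{1/p^N})$ has group $\Hom(V,\mu_{p^N})\rtimes(\ZZ/p^N)^\times$. It is solvable over $F$, and its maximal abelian subextension $F(\mu_{p^N})$ is totally ramified above $p$. So it is linearly disjoint from $\tilde F$, and a follows from Chebotarev's theorem. For b, let $V$ consist of the classes whose valuations outside $T$ are divisible by $p^N$, and take $\alpha=-\sum\psi_v$. Class field theory then provides $\psi$.
\end{proof}

We take limits over $N$ along a fixed non-principal ultrafilter. A sequence in $R$ has a limit in the $p$-adic completion of the ultrapower of $R$. This is again the ring of Witt vectors of an algebraically closed field. We enlarge $R$ in this way finitely many times, and continue to call it $R$. Scalars lie in a complete algebraically closed field containing $R$ and $\CC_p$.

A \emph{configuration} for a Galois extension $L/F$ is a finite set $Q$ of sequences $(q_N)$ of primes. We require that, for almost all $N$, these primes be distinct, split in $L$ and of norm $1$ modulo $p^N$. Each carries a homomorphism $\log_q$ that is surjective on units. Put $\psi_q=x_q\ord_q+\log_q$.

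Let $h$ be the class number of $L$, and $\varpi_q$ a generator of the $h$-th power of a prime above $q$. In the limit, $\lambda_\psi$ gives an equivariant matrix $\mathbf m(x)$ from $\cO_L^\times\oplus\bigoplus\ZZ[G]\varpi_q$ to $Y_Q$. If $\rho$ has no trivial constituent, then $D(\rho)=\lim D_{\emptyset,Q}(\rho;\psi)$ is a polynomial in $x$. Up to a non-zero constant, it is the determinant of $\mathbf m(x)$ on the $\rho$-part. For $\rho=\chi$ it has degree at most one in each variable.

\begin{lem}\label{generic}
Every configuration can be enlarged so that $\mathbf m(x)$ is injective for generic $x$, and so that the $D(\chi)$, $\chi\ne1$, are irreducible, are pairwise non-proportional, and all involve one common variable.
\end{lem}

We call such a configuration \emph{generic}.

\begin{proof}
Apply Lemma \ref{cheb}.a to $L$ and its ray class field modulo $\p^{N+1}\prod q$. We can add a principal prime $(\varpi)$, prescribing both $\beta=\lambda_\psi(\varpi)$ and the restriction $\alpha$ of the new logarithm to the old source. The new matrix is
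\[
\begin{pmatrix}\mathbf m&\beta\\ \alpha&x'+s\end{pmatrix}.
\]
Here $\alpha$ and $\beta$ range over Zariski dense lattices of equivariant maps, while $s\in\ZZ_p[G]$ is not controlled.

If $\mathbf m$ has a kernel on some $\rho$-part, it also has a cokernel there. Choose $\alpha,\beta$ so that $\beta\alpha$ induces a non-zero map between them. The Schur complement is $\mathbf m-\beta\alpha/x'+O(x'^{-2})$, so the generic kernel shrinks. Repeating this, we make $\mathbf m$ injective. One more prime makes each $D(\chi)$ non-constant.

Add a last prime. On the $\chi$-part the determinant becomes $(x'+s)\det\mathbf m-\alpha\adj(\mathbf m)\beta$. The polynomial $\det\mathbf m$ is square-free, so none of its factors divides $\adj(\mathbf m)$. For generic $\alpha,\beta$ it is therefore prime to $\alpha\adj(\mathbf m)\beta$, and the new determinant is irreducible. If two of the new determinants were proportional, the corresponding non-constant functions $\alpha\mathbf m^{-1}\beta$ would differ by a constant. This fails generically, since the $\chi$-components of $\alpha$ can be scaled independently.
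\end{proof}

\subsection{A Gross--Stark formula}

Let $\chi\neq1$, with $F(\chi)$ admissible, and let $S_\chi$ be its set of ramified primes. Let $Q$ be a configuration for $F(\chi)/F$. By Lemma \ref{cheb}.b there is a non-empty set $V$ of boundedly many primes, with $\chi(v)\neq1$, such that every family $(\psi_q)$ comes from a character unramified outside $Q\cup V$. Put
\[
\kappa(\chi)=\lim\ \chi(\kappa_{S_\chi\cup V,Q})\prod_{v\in V}(1-\chi(v)^{-1})^{-1}.
\]
The Euler factor relation for $\theta$ shows that this is independent of $V$. It is a polynomial of degree at most one in each $x_q$. The same relation shows that the coefficient of $x_q$ is the polynomial attached to $Q\smallsetminus q$, as is also true for $D(\chi)$.

Call a relation $\sum n_i\Ind_{F_i}^F\chi_i=0$ \emph{regular} if some $\sigma\in G_F$ has no non-zero fixed vector in any $\Ind\chi_i$. For a regular relation and a configuration pulled back from $F$, we have
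\begin{equation}\label{artin}
\prod_{n_i>0}\kappa(\chi_i)^{n_i}=\prod_{n_i<0}\kappa(\chi_i)^{-n_i}.
\end{equation}
To see this, globalize $(\psi_q)$ using a prime $v_0$ with Frobenius $\sigma$, and take leading terms in the Artin formalism for $\theta$.

\begin{thm}\label{gs}
We have $\kappa(\chi)=c(\chi)D(\chi)$, with a constant $c(\chi)\ne0$ independent of the configuration.
\end{thm}

\begin{proof}
\emph{Step 1: the formula up to a permutation.} Let $L=F(\chi)$ and let $Q$ be generic. Take $x\in\ZZ_p^Q$ with $\mathbf m(x)$ injective, and globalize $(\psi_q)$ using a prime $v_0$ inert in $L$. Within a suitable ideal class, we may also prescribe the ray class of $v_0$ modulo $\p^{N+1}\prod q$. We can therefore arrange that $D_{\{v_0\},Q}(1;\psi)$ has a non-zero limit.

Now take leading terms in $\theta_L=\prod_{\chi'}\theta_F(\chi')$, where $\chi'$ runs over the powers of $\chi$. Apply Proposition \ref{cnf}.b to $L$ and to $F$. After cancelling the trivial character and the Euler factors at $v_0$, we find
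\[
\prod_{\chi'\neq1}\kappa(\chi')=\frac{\gamma_L}{\gamma_F}\prod_{\chi'\ne1}D(\chi').
\]
This holds for a Zariski dense set of $x$, hence identically. Each $\kappa(\chi')$ has degree at most one in the common variable. By unique factorization, $\kappa(\chi)=c(\chi)D(\pi\chi)$ for a unique non-trivial power $\pi\chi$ of $\chi$, with $c(\chi)\neq0$. Any two configurations lie in a common generic one, up to an affine change of the variables. Extracting coefficients shows that the same identity holds for all configurations. It remains to prove $\pi\chi=\chi$.

\emph{Step 2: cyclic base change.} Let $F_1/F$ be cyclic and linearly disjoint from $F(\chi)$, and write $\pi(\chi|_{F_1})=\chi^a|_{F_1}$. Use a generic configuration for $F_1(\chi)/F$. By \eqref{artin}, $D(\pi\chi)$ divides $\prod_\eta D(\chi^a\eta)$, where $\eta$ runs over the characters of $F_1/F$. So $\pi\chi=\chi^a$.

\emph{Step 3: characters of $k$.} If $F=k$, then $u$ is a unit of every abelian group ring by \cite{BH}. Hence \eqref{kron} and Lemma \ref{bock} give $\kappa(\chi)=\gamma(\chi)D(\chi)$, and $\pi\chi=\chi$.

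\emph{Step 4: crossing.} In general, let $\tilde L/k$ be an admissible Galois extension containing $F(\chi)$. Choose a character $\chi_0$ of $k$ of the same order as $\chi$, unramified at $p$, and totally ramified at a prime that is unramified in $\tilde L$. Write $\pi(\chi_0|_{\tilde L})=\chi_0^a$. By Step 2, the same exponent works over every $E$ with $\tilde L/E$ cyclic.

Let $E$ be any intermediate field. By Artin's induction theorem, a multiple of the trivial character of $\Gal(\tilde L/E)$ is an integral combination of characters $\Ind_C1$ with $C$ cyclic. Twisted by $\chi_0$, this is a regular relation. So \eqref{artin}, for a generic configuration, shows that $\pi(\chi_0|_E)=\chi_0^a$. Taking $E=k$ gives $a=1$, and then $\pi(\chi_0|_F)=\chi_0$.

Finally, $F_1=F(\chi\chi_0^{-1})$ is linearly disjoint from each of $F(\chi)$ and $F(\chi_0)$, and $\chi=\chi_0$ over $F_1$. Two applications of Step 2 give $\pi\chi=\chi$.
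\end{proof}

Put $U(\chi)=c(\chi)u(\chi)$ for $\chi\ne1$. The empty configuration gives
\begin{equation}\label{tuf}
\theta_S(\chi)=U(\chi)\ff_S(\chi).
\end{equation}
By \eqref{artin} and Lemma \ref{generic}, $U$ respects regular relations.

\subsection{Integrality}

\begin{lem}\label{key}
Let $L/F$ be an admissible abelian extension with group $H$, and let $S\ne\emptyset$ contain the ramified primes. Put $X'=\ker(X_S\to Y_\emptyset)$. For $\sigma\in H$ and $j\in\Fitt_{\ZZ_p[H]}X'$, the function $\chi\mapsto\chi((1-\sigma)j)\,U(\chi)$, taken to be $0$ at $\chi=1$, comes from $R[H]$.
\end{lem}

\begin{proof}
Let $Q$ be a configuration, and globalize $(\psi_q)$ using a prime $v_0$ with Frobenius $\sigma^{-1}$. Consider the limit of $\kappa_{S\cup v_0,Q}$ in $R[H]$. If $\chi$ is trivial on a decomposition group above $S\cup\{v_0\}$, its $\chi$-component vanishes, by Proposition \ref{cnf}.a with that prime moved into $Q$. For such $\chi$ we also have $\chi((1-\sigma)j)=0$. For the other $\chi$, the component is $(1-\chi(\sigma))c(\chi)D_{S,Q}(\chi;\psi)$ by Theorem \ref{gs}. Since it has degree at most one in each $x_q$, this element stays in $R[H]$ when we substitute $x_q\in\ZZ_p[H]$. So it suffices to realize a set of generators $j$ in the form $D_{S,Q}/u$, up to units.

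Choose a configuration $Q_1$ whose primes generate the class group of $L$. The target of $f$ for $S\cup Q_1$ splits as $Y_{Q_1}\oplus P''$, and $f:P\to P''$ has cokernel $X'$. So $\Fitt X'$ is generated by the elements $\det(\alpha\oplus f)$, for boundedly many maps $\alpha:P\to Y_{Q_1}$. The limits of these elements generate it as well.

Given $\alpha$, add one principal prime $(\varpi_i)$ for each basis vector of $Y_{Q_1}$. Choose them so that:
\begin{itemize}
\item the $\lambda_\psi(\varpi_i)$ form a basis of $Y_{Q_1}\otimes R$;
\item the new logarithms restrict to $\alpha$;
\item the logarithms at each new prime vanish on the other $\varpi_i$.
\end{itemize}
The new matrix is $\left(\begin{smallmatrix}\lambda_\psi&B\\ \alpha&x+s\end{smallmatrix}\right)$, with $B$ invertible and $s$ diagonal over $\ZZ_p[H]$. At $x=-s$ we get $D_{S,Q}/u=\pm\det B\cdot\det(\alpha\oplus f)$.
\end{proof}

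\begin{lem}\label{mu}
Let $\beta$ be a character of $F$ of order prime to $p$, unramified at $p$ and possibly trivial. Let $\Sigma$ be a finite set of primes. There are a configuration $Q$ for $F(\beta)/F$, primes $v_0$, and characters $a_N:G_F\to\ZZ/p^N$ with the following properties. The $a_N$ are unramified outside $Q\cup\{v_0\}$, are surjective on inertia there, and have local component $\ord_v$ for $v\in\Sigma$. Moreover $D_{S_\beta\cup v_0,Q}(\beta;a_N)/u(\beta)$ tends to a unit.
\end{lem}

\begin{proof}
Suppose $\beta\ne1$. Apply the last construction to $F(\beta)$ and a set $S$ for which $\beta$ is regular. The $\beta$-part of $X'$ is zero and the Euler factors are units. So the integral polynomial $D(\beta)/u(\beta)$ has non-zero reduction. Having degree at most one in each variable, it takes a unit value on $\ZZ_p^Q$. Globalize with $\beta(v_0)\neq1$.

Suppose $\beta=1$. Take for $\alpha$ a split injection of $\cO_{F,Q_1}^\times\otimes\ZZ_p$ into $Y_{Q_1}$. The construction makes $\lambda_\psi$ a split injection on $Q$-units, with cokernel of rank one. Globalize with a principal prime $v_0$ whose generator maps to a basis of this cokernel.
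\end{proof}

Let $L/F$ be abelian with group $H$. A \emph{family} is a sequence of characters $a_N:G_F\to(\ZZ/p^N)^g$. We require that they be ramified at a non-empty set $T$ of boundedly many primes, all prime to $p$ and unramified in $L$. Let $S$ be the union of $T$ and the primes ramified in $L$. Each $v\in S$ has a limiting decomposition group $G_v\subset H\times\ZZ_p^g$. The family is \emph{ample} if the image of $G_v$ in $\ZZ_p^g$ is non-zero for all $v\in S$, and has rank two for $v\in T$. The elements $\theta_S$ and $\ff_S$ have limits in $\Lambda=R[H][[\ZZ_p^g]]$.

\begin{prop}\label{hartogs}
For an ample family there is a unique $\UU\in\Lambda$ such that $\UU(\chi\xi)=\lim U(\chi\cdot\xi\circ a_N)$ for every character $\chi\xi$ of finite order that is non-trivial on each $G_v$. We have $\theta_S=\UU\ff_S$.
\end{prop}

\begin{proof}
These characters are Zariski dense, which gives uniqueness. With \eqref{tuf} it also gives the last assertion.

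Let $J$ be the product over $v\in S$ of the augmentation ideals of the $G_v$. At each level, $J$ annihilates $X'$, which has boundedly many generators. So Lemma \ref{key} applies to all elements of a fixed power $J^m$. In the limit we obtain an element $\UU$ of the total ring of fractions of $\Lambda$, with the stated values and with $J^m\UU\subset\Lambda$.

Since $\Lambda$ is Cohen--Macaulay, it suffices to show that $\UU$ is regular at each prime of height one. A prime above $p$ does not contain $J$, because every $G_v$ is infinite. Any other prime lies on the component of a single $\chi$, and there we may replace $L$ by $F(\chi)$. After inverting $p$, the factors of $J$ from $S_\chi$ are then the unit ideal, and those from $T$ have height at least two.
\end{proof}

For a homomorphism $x$ on the virtual characters of $G$ and a subgroup $H$, let $x_H$ denote the function $\chi\mapsto x(\Ind_H^G\chi)$ on the characters of $H^{ab}$.

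\begin{prop}\label{x}
Let $L/K$ be a Galois extension of admissible fields with group $G$. There is a homomorphism $x$ on the virtual characters of $G$ such that:
\begin{enumerate}[label=\alph*.]
\item $x_H\in R[H^{ab}]^\times$ for every subgroup $H$;
\item $x=\gamma u$ on virtual permutation characters;
\item for subgroups $H\subset H'\subset H''$ as in Lemma \ref{wall}, there are $c\in R^\times$ and $h\in(H^{ab})^C$ with $x_H\equiv c\,h\,\varphi(\ver x_{H'})$ modulo $\Tr_CR[H^{ab}]$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The families.} For each intermediate field $E$, and each character $\beta$ of $\Gal(L/E)$ of order prime to $p$, choose $a_{E,\beta}$ by Lemma \ref{mu}. Take for $\Sigma$ the primes above those ramified in $L/K$.

Next apply Lemma \ref{cheb}.a over $\QQ$ to choose primes $r_1$ and then $r_2$, both split in the Galois closure of $L$. Let $\psi_i$ be a Dirichlet character of conductor $r_i$ onto $\ZZ/p^N$. The Kummer conditions let us make $\psi_2(r_1)$ a unit, and $\psi_1$ a unit on the residue characteristics of all primes ramified in $L/K$ or in some $a_{E,\beta}$. The Frobenius conditions let us make $\psi_1(r_2)$ a unit. They also let us give each $a_{E,\beta}(\sigma_v)$, for $v\mid r_1r_2$, a non-zero limit; this only requires avoiding finitely many hyperplanes. The families $(\psi_1,\psi_2)$ and $(\psi_1,\psi_2,a_{E,\beta})$ are then ample for every abelian subextension of $L/K$ over whose base they are defined.

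\emph{Definition of $x$.} Let $\UU_H$ be given by Proposition \ref{hartogs} for $H^{ab}$ and the family $(\psi_1,\psi_2)$, and let $x_H\in R[H^{ab}]$ be its value at $\xi=1$. By uniqueness, the families in three variables give the same value. Any relation between induced linear characters of $G$ becomes regular after a twist by some $\xi\neq1$ of $(\psi_1,\psi_2)$. So the $\UU_H$ satisfy the corresponding product identity, and so do the $x_H$.

For $E=L^H$, restrict $\theta_S=\UU\ff_S$ to the trivial character of $H$ and to the axis of $a_{E,1}$. Cancel the Euler factors at the unramified primes, which are non-zero. Proposition \ref{cnf}.b and Lemma \ref{bock} give $x_H(1)=\gamma_E\,u(\Ind_H^G1)$. This is a unit. Since $\prod_\chi x_H(\chi)=x_{[H,H]}(1)$, every $x_H$ is a unit. By Brauer's theorem the $x_H$ define a homomorphism $x$, and it satisfies a and b.

\emph{Proof of c.} Modulo traces, only the components of the $C$-invariant characters of $H$ of order prime to $p$ survive. Each of them extends to a character $\beta$ of $H''$ of order prime to $p$. Fix $\beta$, put $E=L^{H''}$, and work on the $\beta$-component of $\Lambda$ for the family $(\psi_1,\psi_2,a_{E,\beta})$. Theorem \ref{D}, Lemma \ref{wall} and the equality $\theta_S=\UU\ff_S$ give, in the limit,
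\[
\bigl(\UU_H-c\,h\,\varphi(\ver\UU_{H'})\bigr)\,\ff_{S,H}=0\qquad\text{in }\hat H^0(C,\Lambda).
\]
This ring is a direct sum of modules $R_s[[\ZZ_p^3]]$. On our component it has a single associated prime, the kernel of $\beta$ modulo $p$. Modulo this prime, the Artin formalism gives $\ff_{S,H}(\beta)\equiv\ff_{S,H''}(\beta)^{|C|}$. The latter is non-zero: restrict it to the axis of $a_{E,\beta}$, and use Lemmas \ref{bock} and \ref{mu} and the non-vanishing of the Euler factors. So $\ff_{S,H}$ can be cancelled. Now set $\xi=1$.

The elements $c$ and $h$ can be taken independent of $\beta$, by applying Theorem \ref{D} to the compositum of all these families. Taking augmentations shows that $c$ is a unit.
\end{proof}

Taking one more limit, over $L$, we may assume that $x$ is defined on all Artin characters of $K$ unramified at $p$, and that a--c hold at every finite level.

\section{The non-abelian congruences and the special value theorem}\label{final}

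\begin{prop}\label{pgroup}
Let $\Delta\times P$ be a subgroup of $G$, with $\Delta$ cyclic of order prime to $p$ and $P$ a $p$-group. On its characters, $\log x\circ\Ind=\log\Det y$ for some $y\in R[\Delta\times P]^\times$ lifting $x_{\Delta\times P}$.
\end{prop}

\begin{proof}
We treat one character of $\Delta$ at a time, and twist by it. Thus $x$ becomes a function on the characters of $\mathcal G$, the Galois group of the maximal pro-$p$ extension of $L^{\Delta\times P}$ unramified at $p$. The group $P$ is a quotient of $\mathcal G$.

Let $\cH\subset\cH''$ be open subgroups of $\mathcal G$, with $\cH$ normal in $\cH''$. Then
\begin{equation}\label{descent}
(\cH^{ab})^{\cH''}=\ver(\cH''^{ab}).
\end{equation}
Indeed, this holds for absolute Galois groups of totally imaginary fields, which have strict cohomological dimension two \cite[3.6.4, 10.2.3]{NSW}. We pass to $\mathcal G$ by dividing by the principal units above $p$, which inject and are cohomologically trivial.

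Write $l=\log x$ as an $R[1/p]$-linear combination of the conjugacy classes of $P$. Let $\Phi(rg)=\varphi(r)g^p$, and put $\tau=l-p^{-1}\Phi l$. We claim that $\tau$ has coefficients in $R$. The sum of its coefficients is in $R$, so it suffices to treat the class of an element $g\neq1$.

Put $H=\langle g\rangle$ and $\Pi=C_P(g)/H$, and let $\cH$ be the preimage of $H$ in $\mathcal G$. Let $Y\subset\cH^{ab}$ be the fibre over $g$. Consider the $\Pi$-invariant distribution
\[
\mu=\log x_\cH-\sum_{H'}\varphi(\ver\log x_{\cH'}),
\]
where $H'$ runs over the cyclic subgroups of $P$ containing $H$ with index $p$. For $b\in P$, the coefficient of $b$ in $\log x_{\langle b\rangle}$ is $[C_P(b):\langle b\rangle]$ times the coefficient of its class in $l$. Applying this to $g$ and to its $p$-th roots, we find that the coefficient of the class of $g$ in $\tau$ is $\mu(Y)/|\Pi|$. So it suffices to prove the following, for each $a\in Y$ with stabilizer $C\subset\Pi$: every $C$-stable compact open set close to $a$ has mass in $|C|R$.

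Suppose $C=1$. Then $a$ lies in none of the images of the transfers, and $\mu=\log x_\cH$ near $a$. Now $\log x_\cH-p^{-1}\Phi\log x_\cH=p^{-1}\log(x_\cH^p/\Phi x_\cH)$ is integral, and $\Phi\log x_\cH$ is supported on $p$-th powers. As $Y$ contains no $p$-th power, $\mu$ is integral near $a$.

Suppose $C=H''/H\ne1$. By \eqref{descent}, $a$ is a transfer from $\cH''$. Since $H$ is central in $H''$, this gives $g=b^{|C|}$ for some $b\in H''$. Hence $H''$ is cyclic, and only its subgroup $H'$ contributes to $\mu$ near $a$. By Proposition \ref{x}.c, near $a$ and at any sufficiently deep finite level, we have $\mu=\log(1-T)$ with $T$ a trace from $C$. Here we use that $\log h=0$, and that $\log c$ is supported at the identity.

Write $T=\sum_{i\in I}r_ia_i$, indexed equivariantly by a free $C$-set $I$, with $r_i\in R$ and with group elements $a_i$. Then $T^m/m$ is a sum over cyclic words of length $m$ in $I$. Each word contributes its monomial, divided by the order of its group of rotational symmetries. If $p$ divides this order, the monomial lies over a $p$-th power in $H$. The same is true if the cyclic word is fixed by $H'/H$, because its multiset of letters is then a union of free orbits. So the words that contribute on $Y$ have integral coefficients and are permuted freely by $C$. This proves the claim.

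Divide $x$ by the determinant of a unit lifting $x_P$. Then $\tau$ is integral and has image zero in $R[P^{ab}]$. The group logarithm $(1-p^{-1}\Phi)\log\Det$ maps $1+\ker(R[P]\to R[P^{ab}])$ onto the set of such elements (\cite[Ch.~6]{Tay}; see \cite[\S3]{CPT} for our coefficients). Since $1-p^{-1}\Phi$ is injective, the proposition follows.
\end{proof}

\begin{thm}\label{main}
Let $L/K$ be any Galois extension of admissible fields, with group $G$. There is $y\in R[G]^\times$ such that $u=\Det y$ on all virtual permutation characters.
\end{thm}

\begin{proof}
By Brauer induction from nilpotent subgroups, the kernel of the decomposition map modulo $p$ is generated by the characters $\Ind_H^G(\beta\chi-\beta)$, with $\beta$ and $\chi$ linear and $\chi$ of $p$-power order. By Proposition \ref{x}.a, the reduction of $x$ modulo the maximal ideal is trivial on this kernel. It is therefore the reduction of the determinant of a unit of $R[G]$. Dividing by this determinant, we obtain a function $x_1$ with values in principal units.

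Let $\mathcal L$ be the group of functions $\log\Det y$, for $y\in R[G]^\times$ such that $\Det y$ has values in principal units. It is open, so it contains $p^a\log x_1$ for some $a$. The ring $R$ contains all roots of unity of order prime to $p$. So, by the Witt--Berman theorem \cite[\S12.6]{Ser}, there is an identity $m\cdot1=\sum\Ind_H^G\rho_H$, where $p\nmid m$, the $H$ are $p$-elementary, and the $\rho_H$ are virtual characters of $R[H]$-lattices. Thus
\[
m\log x_1(\rho)=\sum_H\log x_1\bigl(\Ind_H^G(\rho_H\cdot\rho|_H)\bigr).
\]
By Proposition \ref{pgroup}, each term lies in $\mathcal L$. Hence $\log x_1\in\mathcal L$.

So $x$ is the determinant of a unit, times a function with values in $\mu_{p^\infty}$. On rational characters this function takes values in $R$, where there are no non-trivial $p$-power roots of unity. Finally, $\gamma$ is the determinant of a unit, and $x=\gamma u$ on virtual permutation characters.
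\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Choose $L$ and $S$ that work for both sheaves, and let $T,T'$ be the corresponding lattices. The given isomorphism respects the trivializations at closed points, and carries $b_T$ to $b_{T'}$ modulo $p^n$. By \eqref{z}, we have to compare $u(T)$ with $u(T')$.

Take $y$ as in Theorem \ref{main}. Since $T/p^n\simeq T'/p^n$, we have $\Det y(T)\equiv\Det y(T')$ modulo $p^n$. If $T-T'$ is a virtual permutation character, this gives $u(T)\equiv u(T')$. In general a multiple of $T-T'$ is one, by Artin's theorem. Then $u(T)/u(T')\in\ZZ_p^\times$ is congruent modulo $p^n$ to a root of unity in $R$, which must lie in $\mu_{p-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Here $u=\Det y$ on all characters, and $u$ has values in $\ZZ_p^\times$. There is an $a$, depending only on $G$, such that over any unramified coefficient ring every function congruent to $1$ modulo $p^a$ is the determinant of a unit. The condition $u\equiv\Det y$ modulo $p^a$ is a system of polynomial equations over $\mathbb F_p$ in the Witt coordinates of $y$. It has a solution over an algebraically closed field, hence over a finite field $\mathbb F$. So $u\in\Det W(\mathbb F)[G]^\times$, and $u$ is fixed by Frobenius. Taylor's fixed point theorem \cite[Ch.~8]{Tay} states that the invariants of this group are $\Det\ZZ_p[G]^\times$.
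\end{proof}

\begin{thebibliography}{BBDS}
\bibitem[AP]{AP} C. Allday, V. Puppe, \emph{Cohomological methods in transformation groups}, Cambridge Univ. Press, 1993.
\bibitem[BCG]{BCG} N. Bergeron, P. Charollois, L. Garc\'ia, \emph{Eisenstein cohomology classes for $\mathrm{GL}_N$ over imaginary quadratic fields}, arXiv:2107.01992.
\bibitem[Ble]{Bley} W. Bley, \emph{Equivariant Tamagawa number conjecture for abelian extensions of a quadratic imaginary field}, Doc. Math. 11 (2006).
\bibitem[Bou]{Bou} T. Bouganis, \emph{The M\"obius--Wall congruences for $p$-adic $L$-functions of CM elliptic curves}, Math. Proc. Cambridge Philos. Soc. 156 (2014).
\bibitem[Bru]{Bru} A. Brumer, \emph{On the units of algebraic number fields}, Mathematika 14 (1967).
\bibitem[BBDS]{BBDS} D. Bullach, D. Burns, A. Daoud, S. Seo, \emph{Dirichlet $L$-series at $s=0$ and the scarcity of Euler systems}, preprint, 2021.
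\bibitem[BH]{BH} D. Bullach, M. Hofer, \emph{The equivariant Tamagawa number conjecture for abelian extensions of imaginary quadratic fields}, Doc. Math. 28 (2023).
\bibitem[Bur]{Bur} D. Burns, \emph{Equivariant Tamagawa numbers and Galois module theory I}, Compositio Math. 129 (2001).
\bibitem[BF]{BF} D. Burns, M. Flach, \emph{Tamagawa numbers for motives with (non-commutative) coefficients}, Doc. Math. 6 (2001).
\bibitem[BKS]{BKS} D. Burns, M. Kurihara, T. Sano, \emph{On zeta elements for $\mathbb G_m$}, Doc. Math. 21 (2016).
\bibitem[CPT]{CPT} T. Chinburg, G. Pappas, M. J. Taylor, \emph{$K_1$ of a $p$-adic group ring I. The determinantal image}, J. Algebra 326 (2011).
\bibitem[Col]{Col} P. Colmez, \emph{R\'esidu en $s=1$ des fonctions z\^eta $p$-adiques}, Invent. Math. 91 (1988).
\bibitem[CS]{CS} P. Colmez, L. Schneps, \emph{$p$-adic interpolation of special values of Hecke $L$-functions}, Compositio Math. 82 (1992).
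\bibitem[DS]{DS} S. Dasgupta, M. Spie\ss, \emph{Partial zeta values, Gross's tower of fields conjecture, and Gross--Stark units}, J. Eur. Math. Soc. 20 (2018).
\bibitem[dS]{dS} E. de Shalit, \emph{Iwasawa theory of elliptic curves with complex multiplication}, Academic Press, 1987.
\bibitem[GS]{GS} T. Geisser, T. Suzuki, \emph{Special values of $L$-functions of one-motives over function fields}, arXiv:2009.14504.
\bibitem[JN1]{JN} H. Johnston, A. Nickel, \emph{On the $p$-adic Stark conjecture at $s=1$ and applications}, arXiv:1703.06803.
\bibitem[JN2]{JN2} H. Johnston, A. Nickel, \emph{An unconditional proof of the abelian equivariant Iwasawa main conjecture and applications}, arXiv:2010.03186.
\bibitem[Kak]{Kak} M. Kakde, \emph{The main conjecture of Iwasawa theory for totally real fields}, Invent. Math. 193 (2013).
\bibitem[Kat]{Kato} K. Kato, \emph{Lectures on the approach to Iwasawa theory for Hasse--Weil $L$-functions via $B_{dR}$}, Lecture Notes in Math. 1553, 1993.
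\bibitem[KS]{KS} G. Kings, J. Sprang, \emph{Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation}, Ann. of Math. 202 (2025).
\bibitem[Lic]{Lic} S. Lichtenbaum, \emph{The Weil-\'etale topology for number rings}, Ann. of Math. 170 (2009).
\bibitem[Mor1]{Mor} A. Morin, \emph{Special values of $L$-functions on regular arithmetic schemes of dimension $1$}, arXiv:2108.00811.
\bibitem[Mor2]{Mor2} A. Morin, \emph{Weil-\'etale cohomology and the equivariant Tamagawa number conjecture for constructible sheaves in characteristic $p$}, arXiv:2411.07896.
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem[RW]{RW} J. Ritter, A. Weiss, \emph{On the ``main conjecture'' of equivariant Iwasawa theory}, J. Amer. Math. Soc. 24 (2011).
\bibitem[Ser]{Ser} J.-P. Serre, \emph{Linear representations of finite groups}, Springer, 1977.
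\bibitem[Swe]{Swe} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, preprint, 2020.
\bibitem[Tat]{Tate} J. Tate, \emph{Les conjectures de Stark sur les fonctions $L$ d'Artin en $s=0$}, Birkh\"auser, 1984.
\bibitem[Tay]{Tay} M. J. Taylor, \emph{Classgroups of group rings}, Cambridge Univ. Press, 1984.
\bibitem[Tra]{Tran} M.-H. Tran, \emph{Weil-\'etale cohomology and special values of $L$-functions}, arXiv:1611.01720.
\end{thebibliography}

\end{document}
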